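# The power of a random oracle against adaptive adversaries: graph coloring and the mirror game

Claude

*Autonomous unpublished manuscript*

## Abstract

Stoeckl's adversarially robust algorithm for Missing Item Finding reads a long random string for free, and he asked whether such a random oracle is necessary. Chakrabarti and Stoeckl proved that it is. The question remained open for two closely related problems, robust graph coloring and the mirror game. We settle it for both.

For robust semi-streaming coloring of graphs of maximum degree $\Delta$, the number of colors needed was known to lie between $\tilde\Omega(\Delta^2)$ and $O(\Delta^{5/2})$ with an oracle, and between $\tilde\Omega(\Delta^2)$ and $O(\Delta^3)$ without one. We show that, for $n\ge\Delta^4$ and up to polylogarithmic factors, the answers are $\Delta^{2+o(1)}$ and $\Delta^3$. We also determine the whole color–space tradeoff in both models, up to $\Delta^{o(1)}$ and polylogarithmic factors.

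For the mirror game on $N$ numbers, we show that a first player with $s$ bits of secret memory and unlimited private coins avoids losing with probability at most $2^{s-\Omega(N)}$.

## 1. Introduction

A streaming algorithm is *adversarially robust* [BJWY20] if, with high probability, all its outputs are correct even when a computationally unbounded adversary chooses each input after seeing the earlier outputs. An algorithm with $s$ bits of memory has at most $2^s$ states. Following [Sto23, CS24], we distinguish two kinds of randomness.

- A **private-coin** (or random tape) algorithm has a random initial state and uses fresh coins at every transition. Its output is a function of its state. Coins that it wants to reuse must be stored.
- An **oracle** algorithm can also consult, at no cost, a long random string that is fixed at the start and hidden from the adversary.

Against fixed streams the two models are essentially equivalent, by Newman's theorem. Stoeckl [Sto23] asked whether they differ for robust Missing Item Finding, and Chakrabarti and Stoeckl [CS24] showed that they do.

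### 1.1 Robust coloring

The adversary inserts, one at a time, the edges of a simple graph on $V=[n]$ with maximum degree at most a known bound $\Delta$. At all times the algorithm must output a proper coloring $V\to[K]$. *Semi-streaming* means $\tilde O(n)$ bits, where tildes hide polylogarithmic factors in $n$.

On a fixed stream, $\Delta+1$ colors suffice in semi-streaming space [ACK19]. The best previous robust bounds were as follows.

- Chakrabarti, Ghosh and Stoeckl [CGS22, Theorem 1.1] proved that constant-error robust $K$-coloring, for $\Delta+1\le K\le n/2$, needs $\Omega(n\Delta^2/K)$ bits, even with an oracle.
- Assadi, Chakrabarti, Ghosh and Stoeckl [ACGS23] gave semi-streaming algorithms using $O(\Delta^{5/2})$ colors with an oracle and $O(\Delta^3)$ colors without one.
- For $O(\Delta^2)$ colors, the best space bounds were $\tilde O(n\Delta^{1/3})$ with an oracle [ACGS23] and $\tilde O(n\Delta^{1/2})$ without one [CGS22].

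The correct exponent is asked for in [CGS22, ACGS23], and the gap is still reported as open in [CCZ26]. The need for an oracle is raised in [CS24]. We answer both questions. Below, $\log$ has base 2.

**Theorem 1 (algorithms).** Let $n$ be large and let $S$ be an integer with $\log n\le S\le\Delta<n$. For some $\Lambda=\Delta^{O(\log\log S/\log S)}$, there are robust coloring algorithms with $O(nS\log^3n)$ bits and error at most $2/n^2$ that use

- (a) $\Lambda\,\Delta^2/S$ colors, with an oracle;
- (b) $\Lambda\,(\Delta^2/S+\Delta^3/S^3)$ colors, with all random bits drawn at the start and stored in memory.

In particular, $\Delta^{2+o(1)}$ colors suffice in $O(n\log^4n)$ bits with an oracle. (If $\Delta<\log n$, store the graph.)

**Theorem 2 (lower bound).** There is $c>0$ such that the following holds for $\Delta\ge2$, $n\ge\Delta^4$ and $S\ge1$. Every robust private-coin coloring algorithm with $nS$ bits and error at most $1/2$ uses at least
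$$c\,\frac{\Delta^3}{S^3\log^4 n}$$
colors.

Together with [CGS22], these theorems determine both tradeoffs. Suppose $(\log n)^{\omega(1)}\le\Delta\le n^{1/4}$ and the space is $n\Delta^\gamma\log^5n$, where $0\le\gamma\le1$. The optimal numbers of colors are then:

| Model | General $\gamma$ | Semi-streaming |
|---|---|---|
| Oracle | $\Delta^{2-\gamma\pm o(1)}$ | $\Delta^{2\pm o(1)}$ |
| Private coins | $\Delta^{\max(2-\gamma,\;3-3\gamma)\pm o(1)}$ | $\tilde\Theta(\Delta^3)$ |

The upper bound in the last entry is that of [ACGS23].

### 1.2 The mirror game

Let $N$ be even. Alice and Bob alternately name numbers in $[N]$, with Alice first. A player who names a used number loses, and the game is drawn if all numbers get used. Bob can avoid losing with $O(\log N)$ bits by pairing up the numbers.

Garg and Schneider [GS19] proved that a deterministic Alice needs $\Omega(N)$ bits. With a random oracle, $O(\log^3N)$ bits suffice [Fei19, MeN22]. Magen and Naor [MaN22] proved an $\Omega(N)$ bound when Bob can see Alice's memory and past coins. The case of private coins and secret memory remained unresolved, and even polylogarithmic memory had not been ruled out. It is called a major open question in [CS24].

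In this model, Alice's move and next state depend on her current state, Bob's last move, the turn number and fresh coins. Bob sees only her moves.

**Theorem 3.** There is $c>0$ such that the following holds for all large even $N$. For every private-coin Alice with $s$ bits of memory, Bob has a strategy against which she avoids losing with probability at most $2^{s-cN}$.

Since $N$ bits suffice, Alice's space complexity is $\Theta(N)$.

### 1.3 Tools and credit

Our algorithms build on the buffering, hidden hash functions and fast/slow vertices of [CGS22, ACGS23]. The new ingredient is Lemma 5. It uses an online matching construction in the style of [MRS11].

The attack in Theorem 2 uses the insertion of monochromatic pairs from [CGS22]. It also inserts random edges among pairs that the algorithm knows to be non-edges, as in [ACS22]. Learning a bounded secret from outputs is in the spirit of [NR09, Sto23], and Lemma 6 is an entropic analogue of density-restoring partitions [GPW17].

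Theorem 3 uses the random opening of [MaN22] and fingerprints in the style of [KW82].

We use the Chernoff bound in the following form. Let $X$ be a sum of indicators whose conditional probabilities, given the past, are bounded by constants with sum at most $\mu$. Then
$$\mathbb E\,2^X\le \exp(\mu),\qquad\text{and hence}\qquad \Pr[X\ge2\mu]\le \exp(-\mu/3).\tag{1}$$

## 2. The coloring algorithms

We will color each vertex by a hidden hash function, named by a *label*. A hash value is exposed once it is used, so a vertex must never receive the same label twice. We need few labels in total, very few labels in use at any one time, and little memory per vertex. We first solve this scheduling problem.

### 2.1 Scheduling labels

Let $B=2^\beta$ with $\beta\ge1$.

**Lemma 4.** For each $a\in\{0,\dots,\beta\}$ there are a set $Y_a$ of at most $4\cdot2^a$ slots and ordered lists $\Gamma_a(c)\subseteq Y_a$, for $c\in[B]$, of length at most $\beta(\beta+5)$, with the following property. If at most $2^a$ distinct elements of $[B]$ arrive in any order, and each takes the first free slot on its list, then all of them get slots.

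*Proof.* For $a=0$ use one slot. Otherwise use layers $i=a,a-1,\dots,1$, in this order, where layer $i$ has $2^{i+1}$ slots. Give each element $\beta+5$ independent uniform choices in each layer.

The probability that some $2^i$ slots of layer $i$ contain all the layer-$i$ choices of some $2^{i-1}$ elements is at most
$$2^{2^{i+1}}B^{2^{i-1}}2^{-(\beta+5)2^{i-1}}<1.$$
In each layer, fix choices for which this does not happen.

If at most $2^i$ elements reach layer $i$, they occupy at most $2^i$ of its slots, so fewer than $2^{i-1}$ of them fail there. By induction, no element fails in layer 1. ∎

**Lemma 5.** Let $h\ge1$ be an integer, let $k\ge1$, and put $\Psi=(\beta+5)^{3h}$. There are a set $\mathcal L$ of at most $\Psi k$ labels, subsets $I_t\subseteq\mathcal L$ of size at most $\Psi$ for $t\in[B^h]$, and a deterministic procedure with $O(h\beta B\log(2k))$ bits of memory, such that the following holds. On at most $k$ requests made at strictly increasing times in $[B^h]$:

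1. A request at time $t$ is answered with a label in $I_t$.
2. At every moment, the memory determines a set of *live* labels in $\mathcal L$. This set contains every label that will be issued later and no label that has already been issued.

*Proof.* View the times as the leaves, from left to right, of a complete $B$-ary tree of height $h$. For each internal node $z$ and integer $w\ge0$ there is a table $(z,w)$, initially empty, in which children of $z$ may register.

The $r$-th child to register in a table gets a permanent entry $(a,y)$. Here $a=\lfloor\log r\rfloor$, and $y\in Y_a$ is assigned by Lemma 4 among the children in this table with the same $a$. There are at most $2^a$ such children. So the assignment succeeds, and the entries of a table are distinct.

Consider a request at leaf $z_0$, with ancestors $z_1,\dots,z_h$. Put $w_0=0$, and for $j=1,\dots,h$ do the following:

- Register $z_{j-1}$ in table $(z_j,w_{j-1})$, unless it is already there.
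- Let $(a_j,y_j)$ be its entry, and put $w_j=w_{j-1}+a_j$.

We say that the request reaches $z_j$ with weight $w_j$. The label issued is $((a_j,y_j))_{j\le h}$.

*Counting labels.* If a request reaches $z_j$ with weight $w_j$, then at least $2^{w_j}$ requests have so far been made in the subtree of $z_j$. This follows by induction on $j$, because table $(z_j,w_{j-1})$ holds at least $2^{a_j}$ children, each reached by some request with weight $w_{j-1}$. Hence $2^{w_h}\le k$.

Let $\mathcal L$ consist of all sequences with $y_j\in Y_{a_j}$ and $2^{a_1+\dots+a_h}\le k$. Then $|\mathcal L|\le(\beta+1)^h4^hk\le\Psi k$.

At time $t$, each $y_j$ lies in $\Gamma_{a_j}(c_j)$, where $c_j$ is the position of $z_{j-1}$ among its siblings. This leaves at most $((\beta+1)\beta(\beta+5))^h\le\Psi$ labels, which form $I_t$.

*Live labels.* A label determines $w_0,\dots,w_h$. Define its *trace* by starting at the root. From a node $z$ of height $j$, move to the child whose entry in table $(z,w_{j-1})$ is $(a_j,y_j)$, and stop if there is none. Entries are permanent, so traces only grow over time. Once a label is issued, its trace ends at the leaf where it was issued.

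Before the first request, all labels are live. Afterwards, let $t$ be the time of the latest request, and call a label live if its trace stops at an internal node that is an ancestor of $t$. Issued labels are not live.

Suppose a label will be issued at time $t'>t$. Its current trace ends at a node $z$ on the path to $t'$. The leaves below $z$ form an interval that contains both $t'$ and some past request. This interval therefore contains $t$. So $z$ is an internal ancestor of $t$, and the label is live.

*Memory.* To serve requests and test liveness, it suffices to keep $t$ and the tables at its ancestors. There are at most $h(1+\log k)$ nonempty such tables, each taking $O(B\beta)$ bits. ∎

### 2.2 Proof of Theorem 1(a)

Put $x=\Delta/S\ge1$. Let $B=2^\beta$ be the largest power of two not exceeding $S$, let $h=\lceil\log_B\Delta\rceil$, and let $\Psi$ be as in Lemma 5. Since $h\le2\log\Delta/\beta$, we have $\Psi=\Delta^{O(\log\log S/\log S)}$.

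**Epochs and classes.** Split the stream into epochs of $nS$ edges. There are at most $\lceil x/2\rceil\le x$ epochs. A *buffer* holds the edges of the current epoch. The *class* of a vertex is
$$\rho(v)=\lfloor\log(1+\deg_{\rm buffer}(v)/S)\rfloor .$$
There are $J=1+\lfloor\log(1+x)\rfloor\le\Psi$ classes. A vertex of class $\rho$ has buffer degree less than $2^{\rho+1}S$.

Every vertex enters class 0 at the start of each epoch, and enters each class at most once per epoch. Entering class $\rho\ge1$ takes at least $2^{\rho-1}S$ incident edges in one epoch. Thus, for every $\rho\ge0$, a vertex enters class $\rho$ at most $k_\rho=2x/2^\rho$ times. Note that $k_\rho\ge1$.

**Base colors.** For each pair $(v,\rho)$, run a copy of Lemma 5 with $k=k_\rho$, using the epoch number as the time. The vertex $v$ requests a label from this copy whenever it enters class $\rho$.

For every $v$, $\rho$ and label $\lambda$, the oracle supplies an independent uniform value
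$$\phi_\rho(v,\lambda)\in[P_\rho],\qquad P_\rho=\lceil Jx\Psi k_\rho\rceil .$$
The *base color* of a vertex $v$ with current class $\rho$ and current label $\lambda$ is $(\rho,\lambda,\phi_\rho(v,\lambda))$.

**Updates.** When an edge $uv$ arrives, add it to the buffer. Also *save* it permanently if, for some $\rho$, some label $\lambda$ is live for both $(u,\rho)$ and $(v,\rho)$ and satisfies $\phi_\rho(u,\lambda)=\phi_\rho(v,\lambda)$. Then update the classes and labels. Abort if some vertex has $10S$ saved edges.

**Output.** Consider an edge whose endpoints currently have the same base color. If it arrived in this epoch, it is in the buffer. Otherwise the common label was issued to both endpoints after the edge arrived. That label was then live for both, so the edge was saved.

The algorithm therefore knows all such edges. It colors the graph they form greedily, in a fixed vertex order. It gives each vertex the pair (base color, greedy color) and renumbers the pairs in use. This coloring is proper.

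In any epoch, class $\rho$ uses at most $\Psi P_\rho$ base colors and at most $2^{\rho+1}S+10S\le12\cdot2^\rho S$ greedy colors. The total number of colors is at most
$$\sum_\rho \Psi P_\rho\cdot12\cdot2^\rho S=O(J^2\Psi^2x^2S)=O(\Psi^4\Delta^2/S).$$

The buffered and saved edges take $O(nS\log n)$ bits. The $nJ$ label procedures take $O(nS\log^3n)$ bits.

**Probability of aborting.** We analyze the version that never aborts, against an adversary that we may take to be deterministic. Labels and live sets are functions of the edge sequence. The output is a function of the edge sequence and the values $\phi_\rho(w,\lambda)$ for which $\lambda$ has already been issued to $(w,\rho)$. In particular, it does not depend on which additional edges happen to be saved.

Fix a vertex $v$, and expose the oracle as follows.

- At the start, expose all values of $v$.
- When $\lambda$ is issued to $(w,\rho)$, expose $\phi_\rho(w,\lambda)$.
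- When an edge $uv$ is tested for saving, expose all values of $u$.

The exposed values determine the stream so far and which earlier edges at $v$ were saved. The edge $uv$ arrives only once, so just before its test the values of $u$ at live labels are unexposed. Its conditional probability of being saved is thus at most $\sum_\rho\Psi k_\rho/P_\rho\le1/x$.

By (1), the number $X_v$ of saved edges at $v$ satisfies $\mathbb E\,2^{X_v}\le\exp(\Delta/x)=\exp(S)$. Therefore
$$\Pr[X_v\ge5S]\le\exp(S)\,2^{-5S}\le n^{-3}.\tag{2}$$
A union bound over $v$ finishes the proof. ∎

### 2.3 Proof of Theorem 1(b)

Call class $\rho$ *fast* if $\Psi k_\rho\le S$, and *slow* otherwise. Treat fast classes as before, but store their tables $\phi_\rho$. Each table takes $O(nS\log n)$ bits.

For slow classes, discard the labels. Let $P$ be a power of two in $[x^2,2x^2)$. For each possible epoch $i$, independently draw a $(5S+1)$-wise independent function $g_i:V\to[P]$. These functions take $O(\Delta\log n)$ bits in total. In epoch $i$, a vertex $v$ in a slow class has base color $(\text{slow},g_i(v))$. An arriving edge $uv$ is now also saved if $g_i(u)=g_i(v)$ for some later epoch $i$.

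As before, the algorithm knows every edge whose endpoints share a base color. A slow vertex has buffer degree less than $2^{\rho+1}S<4\Psi x$. So slow vertices use $O(x^2(\Psi x+S))$ colors, which is within the claimed bound.

After conditioning on the $g_i$, inequality (2) still bounds the edges saved because of fast classes. For the remaining edges, fix $v$. Let $Z_i$ count the edges $uv$ from epochs before $i$ with $g_i(u)=g_i(v)$. The edges of those epochs are determined by $\phi,g_1,\dots,g_{i-1}$. Conditioned on these,
$$\mathbb E\,2^{\min(Z_i,5S)}\le\sum_{j\le5S}\mathbb E\binom{Z_i}{j}\le\sum_j\binom\Delta jP^{-j}\le\exp(\Delta/P).$$
Multiplying over at most $x$ epochs gives $\Pr[\sum_iZ_i\ge5S]\le\exp(S)2^{-5S}\le n^{-3}$. Hence the algorithm aborts with probability at most $2/n^2$. ∎

## 3. The lower bound without an oracle

After reading a random graph, an algorithm can certify only a sparse set $C$ of non-edges. Almost all pairs that it later colors alike must lie in $C$. Without an oracle, $C$ has low entropy, so the adversary can learn the parts of $C$ that the algorithm uses. It then inserts a second, much denser, random graph inside the parts it has learned.

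For $S=1$, and ignoring logarithms, the usable pairs now have density about $\Delta^{-2}$. But a probe of $2K$ random vertices extracts usable pairs of density about $\Delta/K$. This forces $K\gtrsim\Delta^3$.

In this section entropy $\mathrm H$ is measured in nats, and a graph is identified with its set of edges. A *$p$-random* subset contains each element independently with probability $p$.

### 3.1 Two lemmas

**Lemma 6.** Let $G$ be a $p$-random subset of a finite set $X$, and let $M$ be a finitely valued random variable jointly distributed with $G$. There is a set $C\subseteq X$, a function of $(G,M)$, such that
$$\mathrm H(C)\le2\mathrm H(M),\qquad \mathbb E|C|\le2\mathrm H(M)/p,$$
and the following holds. Let $\omega$ be independent of $(G,M)$, and let $A$ be a finitely valued function of $(G,M,\omega)$. Let $R\subseteq X$ be a function of $(M,A,\omega)$ that is almost surely disjoint from $G$. Then
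$$\mathbb E|R\setminus C|\le2\mathrm H(A)/p .$$

*Proof.* Call $(Z,C)$ *admissible* if $Z$ is a function of $(G,M)$ that determines $M$, and $C$ is a function of $Z$ that is almost surely disjoint from $G$. For such a pair, $\Pr[Z=z]\le(1-p)^{|C(z)|}$. Hence $p\,\mathbb E|C|\le\mathrm H(Z)$.

Up to renaming the values of $Z$, there are finitely many admissible pairs. Choose one maximizing $p\,\mathbb E|C|-2\mathrm H(Z)$. Comparison with $(M,\emptyset)$ gives
$$-\mathrm H(Z)\ge p\,\mathbb E|C|-2\mathrm H(Z)\ge-2\mathrm H(M).$$
This proves the first two bounds.

For almost every fixed $\omega$, the pair $((Z,A),\,C\cup R)$ is admissible. By maximality, for that $\omega$,
$$p\,\mathbb E|R\setminus C|\le2\big(\mathrm H(Z,A)-\mathrm H(Z)\big)\le2\mathrm H(A).$$
Average over $\omega$ and use $\mathrm H(A\mid\omega)\le\mathrm H(A)$. ∎

**Lemma 7.** Let $0<\varepsilon\le1/10$, $1\le d\le u\le n/2$ and $\alpha=\varepsilon^3d/(2u)$. Let $F$ be a graph on $V$ with at most $\alpha n^2$ edges, and let $U$ be a uniform $u$-subset of $V$. With probability at least $1-\exp(-\varepsilon u)$, every graph on $U$ of maximum degree at most $d$ has at most $9\varepsilon ud$ edges in $F$.

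*Proof.* Call a vertex a *hub* if its $F$-degree exceeds $\varepsilon^2dn/u$. There are at most $\varepsilon n$ hubs.

Draw $U$ one vertex at a time. Call a draw *bad* if it is a hub, or if it has more than $\varepsilon d$ neighbors in $F$ among the earlier non-hub draws. Those earlier draws have total degree at most $\varepsilon^2dn$, so at most $\varepsilon n$ vertices have the second property.

Each draw is thus bad with conditional probability at most $4\varepsilon$. By (1), there are at most $8\varepsilon u$ bad draws, except with probability $\exp(-\varepsilon u)$. The bad draws then meet at most $8\varepsilon ud$ edges of any graph of maximum degree $d$. The other draws span at most $\varepsilon ud$ edges of $F$. ∎

### 3.2 Parameters

Put $L=\ln n$ and $\varepsilon=1/100$. Let $\eta>0$ be a sufficiently small absolute constant. Implied constants below do not depend on $\eta$.

Suppose, for a contradiction, that an algorithm as in Theorem 2 has palette size
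$$K=\left\lfloor\frac{\eta^3\Delta^3}{S^3L^4}\right\rfloor .$$
Then $K>\Delta$, since the input may be a clique on $\Delta+1$ vertices. This implies $\Delta\ge SL/\eta$. Set
$$u=2K,\qquad d=2\left\lfloor\frac{\eta\Delta}{SL}\right\rfloor,\qquad r=\frac{ud}{4},\qquad T=\left\lfloor\frac{n\Delta}{6ud}\right\rfloor,\qquad k=\left\lceil\frac{nS}{\varepsilon^2T}\right\rceil,$$
$$p=\frac{\Delta}{6n},\qquad q=\frac{\eta\Delta^2}{nSL^2},\qquad b=\left\lceil\frac{24nS}{\varepsilon^2\Delta}\right\rceil .$$

Since $n\ge\Delta^4$ and $\eta$ is small, we have $2\le d\le u\le n/2$ and $1\le T\le n$. It follows that
$$d=\Theta\!\left(\frac{\eta\Delta}{SL}\right),\quad Tr=\Theta(n\Delta),\quad \frac{nS}{\varepsilon^2}\le Tk\le\frac{2nS}{\varepsilon^2},\quad kL=O(\eta u),\quad qb\le\frac\Delta6.\tag{3}$$

### 3.3 The attack

We first describe an experiment that ignores the degree bound. This makes sense because the algorithm is a state machine, so it can be run on any sequence of pairs.

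**Phase 1.** Insert a $p$-random graph $G$, and let $M_0$ be the resulting state. Let $C$ be given by Lemma 6 for $(G,M_0)$. Then
$$\mathrm H(C)\le2nS,\qquad\mathbb E|C|\le12n^2S/\Delta.$$

**Phase 2.** Independently draw a $q$-random set $G'$ of pairs and uniform $u$-sets $U_1,\dots,U_T\subseteq V$. This phase produces samples $f_1,\dots,f_{Tk}$, each a pair or the symbol $\bot$. The pairs *learned* after $j$ samples are
$$N_j=\{e:\ \Pr[e\in C\mid f_1,\dots,f_i]\ge\varepsilon\text{ for some }0\le i\le j\}.$$
Round $t=1,\dots,T$ has three steps.

1. **Mark.** Examine, in a fixed order, the pairs of $N_{(t-1)k}$ not examined before. Mark a pair if each endpoint lies in fewer than $b$ marked pairs. If a newly marked pair belongs to $G'$ and is not already an edge, insert it. Let $W_t$ be the set of all pairs marked so far.

2. **Probe.** Do the following $r$ times. Among the vertices of $U_t$ used fewer than $d$ times in this probe, choose the lexicographically first pair with equal current colors, and insert it. Such a pair exists, because fewer than $2r/d=K$ of the $2K$ vertices are used up.

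   If the chosen pair is already an edge, the algorithm has erred. In that case the probe *fails* and the stream ends. Let $R_t$ be the set of $r$ pairs if the probe is completed, and let $R_t=\emptyset$ otherwise.

3. **Sample.** Draw $f_{(t-1)k+1},\dots,f_{tk}$ independently and uniformly from $R_t$. They equal $\bot$ if $R_t=\emptyset$.

Once the stream has ended, marking continues but nothing is inserted, and all later $R_t$ are empty.

The definition is not circular, since the joint law of $(C,f_1,\dots,f_i)$ depends only on steps already defined. The adversary can compute $N_j$ from the samples and the description of the algorithm. It never needs to see $C$ or the algorithm's state.

Put $N_*=N_{Tk}$. For each pair, the conditional probabilities above form a nonnegative martingale. Doob's maximal inequality gives
$$\mathbb E|N_*|\le\frac{\mathbb E|C|}{\varepsilon}\le\frac{12n^2S}{\varepsilon\Delta}.\tag{4}$$

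**Degrees.** The edges at a fixed vertex come from three sources.

- Its degree in $G$ is binomial with mean at most $\Delta/6$.
- It lies in at most $b$ marked pairs. Membership of a pair in $G'$ is first consulted when that pair is marked. So each is inserted with conditional probability at most $q$, and $qb\le\Delta/6$.
- The number of sets $U_t$ containing it is binomial with mean at most $\Delta/(6d)$. Each contributes at most $d$ edges.

By (1), the maximum degree exceeds $\Delta$ with probability at most $3n\exp(-\Delta/(18d))\le\varepsilon$.

The actual adversary follows the experiment but stops before it would violate the degree bound. It never repeats an edge. Robustness therefore implies that, in the experiment,
$$\Pr[\text{some probe fails}]\le\tfrac12+\varepsilon.\tag{5}$$

### 3.4 Proof of Theorem 2

Choose $j\in[Tk]$ uniformly, and let $t$ be the round in which $f_j$ is drawn. By (5), $\Pr[f_j=\bot]\le\frac12+\varepsilon$. Otherwise $f_j$ is a pair, and at least one of the following events holds:

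- (a) $f_j\notin C$;
- (b) $f_j\in C\setminus N_{j-1}$;
- (c) $f_j\in N_{j-1}\setminus N_{(t-1)k}$;
- (d) $f_j\in N_{(t-1)k}\setminus W_t$;
- (e) $f_j\in W_t$.

Each event includes the condition $f_j\ne\bot$. We show that all five are unlikely.

**(a) Pairs outside $C$.** Let $D=G\cap G'\cap W_T$, and let $\tau$ be the number of completed probes. Let $\omega$ consist of all Phase 2 randomness: $G'$, the sets $U_t$, the sampling coins and the algorithm's coins. Because the algorithm has no oracle, $\omega$ is independent of $(G,M_0)$.

Phase 2 consults $G$ only to skip pairs in $D$ and to detect failure. Hence $R=\bigcup_tR_t$ is a function of $(M_0,D,\tau,\omega)$. The sets $R_t$ are disjoint from one another and from $G$. Lemma 6, with $A=(D,\tau)$, gives
$$\Pr[(a)]=\frac{\mathbb E|R\setminus C|}{Tr}\le\frac{2\mathrm H(D,\tau)}{pTr}=O\!\left(\frac{\mathrm H(D,\tau)}{\Delta^2}\right).$$

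It remains to bound this entropy. Every fixed graph $F$ satisfies $\mathbb E\exp(|G\cap F|-2p|F|)\le1$. The graph $N_*$ takes at most $n^{2Tk}$ values, so $\mathbb E\exp(|G\cap N_*|-2p|N_*|)\le n^{2Tk}$. By Jensen's inequality, (3) and (4),
$$\mathbb E|G\cap N_*|\le2p\,\mathbb E|N_*|+2TkL=O(nSL).$$

Whether a pair lies in $G\cap W_T$ is decided before its membership in $G'$ is consulted. Hence
$$\mathbb E|D|=q\,\mathbb E|G\cap W_T|=O(\eta\Delta^2/L).$$
It follows that $\mathrm H(D,\tau)=O(L(1+\mathbb E|D|))=O(\eta\Delta^2)$. Therefore $\Pr[(a)]=O(\eta)$.

**(b) Pairs of $C$ not yet learned.** Fix $j$ and condition on $f_1,\dots,f_{j-1}$. If $C$ and $f_j$ were drawn independently from their conditional marginals, event (b) would have probability at most $\varepsilon$, by the definition of $N_{j-1}$. By the inequalities of Pinsker and Jensen, its true probability for this $j$ is at most
$$\varepsilon+\sqrt{\mathrm I(C;f_j\mid f_1,\dots,f_{j-1})/2}.$$
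These mutual informations sum to at most $\mathrm H(C)\le2nS$. Averaging over $j$ gives
$$\Pr[(b)]\le\varepsilon+\sqrt{nS/(Tk)}\le2\varepsilon.$$

**(c) Pairs learned in the current round.** Put $F_t=N_{tk}\setminus N_{(t-1)k}$. Given a nonempty $R_t$ and the earlier samples, $f_j$ is uniform in $R_t$. Since $N_{j-1}\subseteq N_{tk}$,
$$\Pr[(c)]\le\frac1{Tr}\sum_t\mathbb E|R_t\cap F_t|.$$

Let $\alpha$ be as in Lemma 7. The $F_t$ are disjoint subsets of $N_*$. So the expected fraction of rounds with $|F_t|>\alpha n^2$ is at most
$$\frac{\mathbb E|N_*|}{\alpha n^2T}=O\!\left(\frac{Su^2}{n\Delta^2}\right)=O(\eta),$$
where the last step uses $n\ge\Delta^4$.

Now condition on the samples before round $t$. Then $U_t$ is uniform, and $F_t$ is one of at most $n^{2k}$ candidate graphs. Apply Lemma 7 to every candidate with at most $\alpha n^2$ edges. By (3), its conclusion holds for all of them, except with probability $n^{2k}\exp(-\varepsilon u)\le\varepsilon$.

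When it holds and $|F_t|\le\alpha n^2$, we have $|R_t\cap F_t|\le9\varepsilon ud=36\varepsilon r$. Thus $\Pr[(c)]\le37\varepsilon+O(\eta)$.

**(d) Pairs learned earlier but not marked.** Such a pair has an endpoint lying in $b$ pairs of $W_t$. By (4), the expected number of these vertices is at most $2\mathbb E|N_*|/b\le\varepsilon n$. This set of vertices is independent of $U_t$. In expectation it therefore meets at most $\varepsilon ud=4\varepsilon r$ pairs of $R_t$. Thus $\Pr[(d)]\le4\varepsilon$.

**(e) Marked pairs.** Fix $t$. Let $M_t$ consist of the samples before round $t$ and the algorithm's state just before probe $t$ (its final state if the stream has ended). Then
$$\mathrm H(M_t)\le nS+2TkL=O(nSL).$$
Moreover, $M_t$ determines $W_t$ and whether the stream has ended. Let $C_t$ be given by Lemma 6 for $(G',M_t)$, so that $\mathbb E|C_t|=O(nSL/q)$.

Let $\omega_t$ consist of $U_t$ and the algorithm's coins for probe $t$. It is independent of $(G',M_t)$. Let $\tilde R_t$ be the set of pairs obtained by running all $r$ steps of the probe without checking for failure. If the stream has already ended, put $\tilde R_t=\emptyset$. This set is a function of $(M_t,\omega_t)$.

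Let $A_t$ be the indicator of $\tilde R_t\cap W_t\cap G'\ne\emptyset$. While the stream is running, every pair of $W_t\cap G'$ is already an edge when probe $t$ starts. So $A_t=1$ implies that probe $t$ fails. At most one probe fails, which gives $\sum_t\Pr[A_t=1]\le1$. By concavity of entropy,
$$\sum_t\mathrm H(A_t)\le1+\ln T=O(L).$$

Consider the set equal to $\tilde R_t\cap W_t$ if $A_t=0$, and empty otherwise. It is a function of $(M_t,A_t,\omega_t)$, it avoids $G'$, and it contains $R_t\cap W_t$. Its pairs lie inside $U_t$, which is independent of $C_t$. Lemma 6 gives
$$\mathbb E|R_t\cap W_t|\le\left(\frac un\right)^2\mathbb E|C_t|+\frac{2\mathrm H(A_t)}q .$$
Summing over $t$ and dividing by $Tr$ yields
$$\Pr[(e)]=O\!\left(\frac{uSL}{nqd}+\frac{L}{nq\Delta}\right)=O\!\left(\frac{KS^3L^4}{\eta^2\Delta^3}+\frac{SL^3}{\eta\Delta^3}\right)=O(\eta).$$

**Conclusion.** Adding the five bounds and the bound for $f_j=\bot$ gives
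$$1\le\tfrac12+44\varepsilon+O(\eta)=0.94+O(\eta).$$
This is false for small enough $\eta$, which proves Theorem 2. ∎

## 4. The mirror game: proof of Theorem 3

Bob first plays randomly, so that the set $T$ of unused numbers is unpredictable. He then plays against a "ghost" Alice who must guess her own memory state. A parity argument shows that, if the ghost does well, then $T$ can be recovered from only a third of its elements.

Say that Alice *survives* if she never names a used number. Our Bob never names one.

### 4.1 The opening and the ghost

Let $t$ be the largest odd integer with $t\le10^{-5}N$. In Phase 1, Bob names uniformly random unused numbers until exactly $t$ remain. It is then Bob's turn.

For a $t$-set $T$, let $\mu(T)$ be the probability that Alice survives Phase 1 and the unused set is $T$. For this to happen, all of Bob's moves must miss $T$. Hence
$$\mu(T)\le\prod_{j=t+2,\,t+4,\,\dots,\,N-1}\left(1-\frac tj\right)\le\left(\frac{t+2}{N}\right)^{t/2}.\tag{6}$$
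The last step uses $\sum_j1/j\ge\frac12\ln\frac{N}{t+2}$.

The *ghost* starts Phase 2 in a uniformly random one of Alice's states and then follows her strategy. Let $Q(a\mid\sigma v)$ be the conditional probability that the ghost replies $a$, given the Phase 2 history $\sigma$ followed by Bob's move $v$. Define it arbitrarily on impossible histories. The kernel $Q$ depends on neither $T$ nor Bob's strategy.

Below we specify a Phase 2 strategy for Bob that depends only on $T$. Let $p_T$ be the probability that the ghost survives it, when the numbers outside $T$ count as used. The ghost starts in each state with probability at least $2^{-s}$. So Alice, from any state, survives this strategy with probability at most $2^sp_T$. Therefore
$$\Pr[\text{Alice survives}]\le2^s\sum_T\mu(T)\,p_T.\tag{7}$$

### 4.2 Bob's strategy

Phase 2 is divided into rounds. At the start of a round, let $\sigma$ be the history and let $T'\subseteq T$ be the unused set. Its size is odd. If $|T'|\le3$, the rounds are over and Bob finishes with arbitrary unused numbers.

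Otherwise, for $v\in[N]$, let $g(v)$ be the number with $Q(g(v)\mid\sigma v)>1/2$, if there is one. Bob uses the first applicable case below, with the least eligible $v\in T'$.

1. **Some $g(v)$ is defined and lies outside $T'\setminus\{v\}$.** Bob plays $v$. The round ends after the reply.

2. **Some $g(v)$ is undefined.** Bob plays $v$ and receives a reply $a$. If $Q(T'\setminus\{v\}\mid\sigma v)\le3/4$, the round ends. Otherwise $Q(T'\setminus\{v,a\}\mid\sigma v)>1/4$, because no number has mass above $1/2$. Bob then plays a sample from $Q(\cdot\mid\sigma v)$ conditioned on $T'\setminus\{v,a\}$. The round ends after the second reply.

3. **Otherwise.** Now $g$ maps $T'$ to itself with no fixed point. Since $|T'|$ is odd, $g$ is not an involution. So some $v\in T'$ has $g(g(v))\ne v$, and then $v,g(v),g(g(v))$ are distinct elements of $T'$. Bob plays $v$. If the reply is $g(v)$ he plays $g(g(v))$, and otherwise he plays $g(v)$. The round ends after the second reply.

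Call a round *short* if it calls for one move by Bob, and *long* if it calls for two. This is determined at the start of the round. The ghost survives a short round with conditional probability at most $3/4$.

Put $\ell=\lceil t/20\rceil$. Let $\mathcal E_T$ be the event that the ghost survives all rounds and fewer than $\ell$ of them are short. Then
$$p_T\le(3/4)^\ell+\Pr[\mathcal E_T].\tag{8}$$

### 4.3 Counting

**Lemma 8.** For large $N$, we have $\sum_T\Pr[\mathcal E_T]\le(48\mathrm eN/t)^{t/3}$.

*Proof.* Fix $T$ and a play $\gamma$ in $\mathcal E_T$, recorded through the last round. Its *fingerprint* is the following pair of unordered sets.

- $X^+\subseteq T$ contains Bob's first move in each round, and the at most three numbers left at the end.
- $X^-\subseteq[N]\setminus T$ contains $g(v)$ for each Case 1 round in which $g(v)\notin T$.

Long rounds use four numbers and short rounds use two, so there are at most $t/4+\ell/2$ rounds. For large $N$,
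$$|X^+|+|X^-|\le t/4+3\ell/2+3\le t/3.$$
The number of possible fingerprints is thus at most $\sum_{i\le t/3}\binom{2N}{i}\le(6\mathrm eN/t)^{t/3}$.

We define a randomized decoder that knows $Q$, $t$ and a fingerprint, but not $T$. It simulates rounds until its history $\sigma$ has length at least $t-3$, drawing the ghost's replies from $Q$. To open a round, it considers the elements $v\in X^+$ not yet in $\sigma$, and chooses:

1. the least $v$ with $g(v)\in X^-\cup\sigma\cup\{v\}$;
2. failing that, the least $v$ with $g(v)$ undefined;
3. failing that, the least $v$ with $g(g(v))\ne v$.

In Cases 1 and 3 it continues exactly as Bob does. In Case 2 it tosses a fair coin to decide whether the round is long. If so, it draws Bob's second move from $Q(\cdot\mid\sigma v)$ without conditioning. It gives up if any step is impossible.

Give the decoder the fingerprint of $(T,\gamma)$, and suppose it has reproduced $\gamma$ up to the start of a round. Since $X^+\subseteq T$ and $X^-\cap T=\emptyset$, each of its candidates satisfies Bob's condition for the same case. Conversely, Bob's actual choice is one of its candidates, by the construction of the fingerprint. So it selects the same case and the same $v$ as Bob.

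It then reproduces the rest of the round with at least $1/8$ of the true probability. The coin loses a factor of 2, and omitting the conditioning loses a factor of at most 4. There are at most $t/3$ rounds, so the decoder produces $\gamma$ with probability at least $8^{-t/3}\Pr_T[\gamma]$.

Finally, $T$ is the union of $X^+$ and the numbers in $\gamma$. Distinct pairs $(T,\gamma)$ with the same fingerprint therefore correspond to distinct outputs of the decoder. Their probabilities $\Pr_T[\gamma]$ sum to at most $8^{t/3}$. Summing over fingerprints proves the lemma. ∎

Combining (6), (7), (8) and Lemma 8 gives
$$\Pr[\text{Alice survives}]\le2^s\left[\left(\frac34\right)^{t/20}+\left(\frac{(48\mathrm e)^2(t+2)^3}{t^2N}\right)^{t/6}\right].$$
We have $(48\mathrm e)^2<2\cdot10^4$, and $(t+2)^3/(t^2N)\le2\cdot10^{-5}$ for large $N$. So the second term in brackets is at most $2^{-t/6}$. Since $t=\Theta(N)$, Theorem 3 follows. ∎

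The proof uses Alice's memory bound only at the end of Phase 1. It also applies when her memory consists of $s$ qubits. In that case the ghost starts in the maximally mixed state, and (7) holds because every density matrix is dominated by the identity.

## 5. What remains open

We do not know whether the factor $\Lambda$ in Theorem 1 can be made polylogarithmic in semi-streaming space. It is polylogarithmic when $S=\Delta^{\Omega(1)}$. Theorem 2 assumes $n\ge\Delta^4$. Some such assumption is needed, since $n$ colors always suffice, but we have not determined the private-coin tradeoff for larger $\Delta$.
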